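\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\polylog}{polylog}

\title{Testing short codes with four queries, with applications to coloring 2-colorable hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{short code} of Barak, Gopalan, H{\aa}stad, Meka, Raghavendra and Steurer replaces the long code by low-degree polynomials. We give a Not-All-Equal test for such a code that reads four bits, has perfect completeness, and has exponentially small error. It yields the following, for every $\e>0$.
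\begin{enumerate}
\item It is quasi-NP-hard to color a 2-colorable 4-uniform hypergraph on $N$ vertices with $2^{(\log N)^{1/3-\e}}$ colors. The best previous hardness for this problem, which was introduced to the PCP literature by Guruswami, H{\aa}stad and Sudan, was $(\log N)^{\Omega(1)}$ colors.
\item The same holds for every uniformity $k\ge4$, and for finding an independent set of density $2^{-(\log N)^{1/3-\e}}$.
\end{enumerate}
The test compares only one column of the matrix attached to a character. We show that such a column inherits the low rank of the matrix, and that an unsatisfiable formula admits no nonzero character of low rank.
\end{abstract}

\section{Introduction}

A hypergraph is \emph{$q$-colorable} if its vertices can be given $q$ colors so that no edge is monochromatic. Suppose we are promised that a $k$-uniform hypergraph on $N$ vertices is 2-colorable. How many colors does an efficient algorithm need? For $k=2$ the answer is two. For $k\ge3$ every known algorithm uses $N^{\Omega(1)}$ colors \cite{AKMR,CF}, while the known hardness results are far weaker.

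Most of these results are built on the \emph{long code}, which lists the value of every Boolean function at the encoded label. Its length is doubly exponential in the bit length of the label, and this confines the resulting hardness to $\polylog N$ colors. Barak et al.~\cite{BGHMRS} proposed keeping only a small family $\mathcal D$ of functions, such as the low-degree polynomials. They showed that a Cayley graph on this \emph{$\mathcal D$-short code}, generated by products of low-degree polynomials, can stand in for the noisy hypercube. They applied this to small set expansion and unique games.

Later work brought the short code to hypergraph coloring and passed the polylogarithmic barrier. The price was more colors in the promise, or larger edges. In this paper we pass the barrier for two colors and edges of size four.

\subsection{Our results}

We call a problem \emph{quasi-NP-hard} if a polynomial-time algorithm for it implies $\mathbf{NP}\subseteq\mathbf{DTIME}(2^{\polylog n})$.

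\paragraph{Two colors and edges of size four.}
Guruswami, H{\aa}stad and Sudan \cite{GHS} proved the first super-constant hardness for hypergraph coloring. They showed that 2-colorable 4-uniform hypergraphs are quasi-NP-hard to color with $\Omega(\log\log N/\log\log\log N)$ colors. Holmerin \cite{Hol} gave a version for independent sets. Saket \cite{Sak} raised the bound to $(\log N)^{c}$ for a small $c>0$, and Bhangale \cite{Bha} obtained a bound of that form under $\mathbf P\ne\mathbf{NP}$. Very recently Bhangale, Krishna Priya KM and Rubin-Toles \cite{BKR} proved quasi-NP-hardness of $(\log N)^{1/8}$ colors already for edges of size three. To our knowledge, larger bounds for 4-uniform hypergraphs with two colors were known only under the weaker promise of being \emph{almost} 2-colorable \cite{KSalmost}. We obtain an exponential improvement under the exact promise.

\begin{itheorem}\label{ithm:four}
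For every $\e>0$, it is quasi-NP-hard to color a 2-colorable 4-uniform hypergraph on $N$ vertices with $2^{(\log N)^{1/3-\e}}$ colors.
\end{itheorem}

\paragraph{Larger edges and independent sets.}
Building on Dinur and Guruswami \cite{DG}, Guruswami, Harsha, H{\aa}stad, Srinivasan and Varma \cite{GHHSV} used the short code to prove hardness of $2^{2^{\Omega(\sqrt{\log\log N})}}$ colors. Their result holds for 2-colorable 8-uniform and for 4-colorable 4-uniform hypergraphs. Khot and Saket \cite{KS} reached $2^{(\log N)^{\Omega(1)}}$ colors for 2-colorable 12-uniform hypergraphs, and Varma \cite{Var} extended this to the two cases of \cite{GHHSV}. Huang \cite{Hua} improved the exponent to $1/10-o(1)$ for uniformity $8$. The next theorem improves on these bounds and contains Theorem~\ref{ithm:four}.

\begin{itheorem}\label{ithm:all}
For every $k\ge4$ and $\e>0$, it is quasi-NP-hard to tell whether a $k$-uniform hypergraph on $N$ vertices is 2-colorable or has no independent set of size $N/2^{(\log N)^{1/3-\e}}$.
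\end{itheorem}

The reduction is deterministic and starts directly from 3SAT. Apart from textbook facts, the only result we import is the line-versus-point low-degree test.

\begin{remark}
A gap to the algorithms remains. We do not obtain $N^{\Omega(1)}$ colors, our reduction takes quasi-polynomial time, and our test does not apply to edges of size three.
\end{remark}

\section{Our techniques}

Think of a vertex as a Boolean function of a hidden label, colored by its value at that label. For any functions $f,f',w,\gamma$, the four functions
\begin{equation}\label{eq:quad}
f,\qquad f+w,\qquad f',\qquad f'+1+w\gamma
\end{equation}
never all take the same value. Indeed, the first two differ where $w=1$, and the last two differ where $w=0$. The two pairs may come from different tables, as long as both tables can express $w$.

This two-pair pattern goes back to H{\aa}stad's test for set splitting \cite{Has}, and it underlies \cite{GHS,Sak}. Those tests use noise that is rarely nonzero, which is expensive in a short code because rare events have high degree. We use a balanced $\gamma$, so that the noise $w\gamma$ is only quadratic. This creates two difficulties.

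\paragraph{The second pair is correlated.}
With balanced noise, the second pair has constant negative correlation. For a set of density $\delta$, the Fourier terms that this produces can be as large as the usual main term $\delta^4$. We do not estimate these terms separately. We group them with the main term, and we bound the whole group from below by $\delta^6$ using a short averaging argument (Lemma~\ref{lem:pos}).

\paragraph{Only one column is compared.}
A character $\alpha$ of the second table defines a matrix $\alpha(w\gamma)$, with rows $w$ and columns $\gamma$. Its eigenvalue under the noise is $2^{-\rank}$, so only characters of low rank matter. The test of \cite{KS} compares entire low-rank matrices across tables. The test \eqref{eq:quad} sees only the function $w$, so it compares a single column. An arbitrary vector is a column of some rank-one matrix, so this appears to say nothing.

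Our remedy is to let the row space contain products $h\gamma'$ of a function $h$ with the noise functions $\gamma'$. A column $\gamma$ then contains a smaller matrix, with entries $\alpha(h\gamma'\cdot\gamma)$. These entries are symmetric in $\gamma$ and $\gamma'$, so the rank of the smaller matrix is at most that of $\alpha$ (Lemma~\ref{lem:column}).

The column that we decode is nonzero, but it need not take the value $1$ on the constant function. We therefore need a game in which \emph{every} nonzero label of low rank fails. This comes from a second use of the short code, now over all variables of the formula. If the formula is unsatisfiable, every nonzero character that respects its clauses has rank exponential in the degree (Lemma~\ref{lem:rank}). A point-versus-surface game makes this rank visible locally.

\paragraph{Sources of the ideas.}
The short code, and the study of its noise graph through its characters, are from \cite{BGHMRS}. Noise given by a product of two random polynomials, and the recursion in Lemma~\ref{lem:rank}, are due to Dinur and Guruswami \cite{DG}. Low-rank labels, their rank gap, and the use of ruled surfaces to test them are due to Khot and Saket \cite{KS}; see also \cite{Hua} and, for the rank gap as a problem in itself, \cite{GRT}. Lemma~\ref{lem:encode} is a form of the sum-check protocol \cite{LFKN}. What we add is the analysis of \eqref{eq:quad} with balanced noise, through Lemmas~\ref{lem:column} and~\ref{lem:pos}.

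\section{Preliminaries}

Logarithms are to base $2$. Fix a 3CNF formula $\varphi$ on $n$ variables, with $n$ sufficiently large, and an integer $\kappa\ge\log^2n$. Let $Q=2^\kappa$ and $\F=\F_Q$. The trace $\Tr(a)=\sum_{j<\kappa}a^{2^j}$ maps $\F$ onto $\F_2$, and every $\F_2$-linear map $\F\to\F_2$ has the form $b\mapsto\Tr(ab)$. All ranks are over $\F_2$. We use the Schwartz--Zippel lemma without comment.

\paragraph{Characters.}
Let $V$ be a finite vector space over $\F_2$. For $A\colon V\to\mathbb R$ and $\alpha\in V^*$, put $\hat A(\alpha)=\E_fA(f)(-1)^{\alpha(f)}$. The characters are the eigenfunctions of every Cayley graph on $V$. Thus for any random $h\in V$ that is independent of the uniform $f\in V$,
\begin{equation}\label{eq:cayley}
\E_{f,h}A(f)A(f+h)=\sum_\alpha\hat A(\alpha)^2\,\E_h(-1)^{\alpha(h)}.
\end{equation}
If $A$ is $\{0,1\}$-valued, then $\sum_\alpha\hat A(\alpha)^2\le1$.

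\paragraph{Low-degree testing.}
A \emph{lines oracle} of degree $\Delta$ assigns to each line $\ell\subseteq\F^\nu$ a polynomial $h_\ell$ of degree at most $\Delta$ on $\ell$. Below, $\ell$ is a uniform line and $q$ is a uniform point on it.

\begin{theorem}[\cite{AS}; in this form, \cite{HKSS}]\label{thm:ldt}
There is an absolute constant $\tau\in(0,1]$ such that the following holds for all $\nu,\Delta$ and $\theta>(\Delta/Q)^\tau$. If $\eta\colon\F^\nu\to\F$ and a lines oracle of degree $\Delta$ satisfy $\Pr[h_\ell(q)=\eta(q)]\ge3\theta$, then some polynomial of degree at most $\Delta$ agrees with $\eta$ on at least a $2\theta$ fraction of $\F^\nu$.
\end{theorem}

From now on we fix
\[
\theta=Q^{-\min(\tau/2,\,1/5)}.
\]
We need the following standard list-decoding form of the theorem, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:list}
Let $\Delta\le\kappa$. For every $\eta\colon\F^\nu\to\F$ there is a list $\mathcal G$ of at most $2/\theta$ polynomials of degree at most $\Delta$ such that every lines oracle of degree $\Delta$ satisfies
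\[
\Pr\bigl[h_\ell(q)=\eta(q)\text{ and }\eta(q)\notin\{G(q):G\in\mathcal G\}\bigr]<3\theta.
\]
\end{lemma}

\section{Large Rank from Unsatisfiability}

In this section we show that an unsatisfiable formula forces characters of the short code to have large rank. We then show that this can be detected from a few values of a polynomial.

\subsection{Characters of the short code}

Let $\cP_D$ be the space of functions $\F_2^n\to\F_2$ of degree at most $D$. We identify a clause of $\varphi$ with the polynomial $p\in\cP_3$ that equals $1$ exactly when the clause is violated. A functional $\lambda\in\cP_D^*$ \emph{respects $\varphi$} if $\lambda(ph)=0$ for all clauses $p$ and all $h\in\cP_{D-3}$. This is vacuous for $D<3$. Evaluation at a satisfying assignment respects $\varphi$.

\begin{lemma}\label{lem:rank}
Suppose that $\varphi$ is unsatisfiable. Let $d_1,d_2\ge1$, and let $\lambda\in\cP_{d_1+d_2}^*$ be nonzero and respect $\varphi$. Then the bilinear form $(f,h)\mapsto\lambda(fh)$ on $\cP_{d_1}\times\cP_{d_2}$ has rank at least $2^{\min(d_1,d_2)-1}$.
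\end{lemma}

\begin{proof}
We use induction on $D=d_1+d_2$. The form is nonzero, because every monomial of degree at most $D$ is such a product $fh$. This settles the case $\min(d_1,d_2)=1$, so assume $d_1,d_2\ge2$.

For $i\in[n]$ and $b\in\F_2$, define $\lambda_{i,b}(f)=\lambda((x_i+b)f)$ on $\cP_{D-1}$. These functionals respect $\varphi$. Suppose that for every $i$ there is $b_i$ with $\lambda_{i,b_i}=0$. Expanding $f\in\cP_D$ in the variables $x_i+b_i$ gives $\lambda(f)=f(b_1,\dots,b_n)\lambda(1)$. Since $\lambda\neq0$ we have $\lambda(1)=1$. Hence $p(b_1,\dots,b_n)=\lambda(p)=0$ for every clause $p$, a contradiction.

So for some $i$, both $\lambda_{i,0}$ and $\lambda_{i,1}$ are nonzero. Consider the rows in $(1+x_i)\cP_{d_1-1}$ and the columns in $x_i\cP_{d_2-1}$. The form vanishes on their product. Its rank is therefore at least the rank of these rows plus the rank of these columns. These two ranks are those of $\lambda_{i,1}$ on $\cP_{d_1-1}\times\cP_{d_2}$ and of $\lambda_{i,0}$ on $\cP_{d_1}\times\cP_{d_2-1}$. By induction, each is at least $2^{\min(d_1,d_2)-2}$.
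\end{proof}

Set $d=\lceil\log\kappa\rceil+1$. List the monomials of degree at most $d$ as $X_i$ for $i\in\{0,1\}^m$, where $X_0=1$ and unused indices get $X_i=0$. We can take $m=O(\log\kappa\log n)$, and so $13m+2\le\kappa$. Define the space of matrices
\[
\cM=\bigl\{(\lambda(X_iX_j))_{i,j}\;:\;\lambda\in\cP_{2d}^*\text{ respects }\varphi\bigr\},
\]
and let $\cM_\F$ be its span over $\F$. If $\varphi$ is unsatisfiable, Lemma~\ref{lem:rank} shows that every nonzero matrix in $\cM$ has rank at least $\kappa$.

\subsection{Detecting rank locally}

For $i\in\{0,1\}^m$, let $L_i$ be the multilinear polynomial that equals $1$ at $i$ and $0$ on the rest of $\{0,1\}^m$. For $Y\in\cM_\F$ and $z,z'\in\F^m$, put
\[
Y(z,z')=\sum_{i,j}Y_{ij}L_i(z)L_j(z'),\qquad
\Phi_{Y,z,z'}(a)=\sum_{j<\kappa}a^{2^j}\,Y(z^{2^j},z').
\]
Powers of $z$ are taken coordinatewise. The map $\Phi_{Y,z,z'}\colon\F\to\F$ is $\F_2$-linear.

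\begin{lemma}\label{lem:local}
If $\varphi$ is unsatisfiable and $Y\in\cM_\F$ is nonzero, then
\[
\Pr_{z,z'}\bigl[\rank\Phi_{Y,z,z'}<\kappa/2\bigr]\le(2m+1)\,Q^{-1/2}.
\]
\end{lemma}

\begin{proof}
Choose $a\in\F$ uniformly. Since $L_i$ has coefficients in $\F_2$, we have $L_i(z^{2^j})=L_i(z)^{2^j}$. Hence
\[
\Phi_{Y,z,z'}(a)=\sum_{j}(s^TY)_j\,L_j(z'),\qquad\text{where }s_i=\Tr(aL_i(z)).
\]
For every nonzero binary vector $u$,
\[
\E_{a,z}(-1)^{\langle u,s\rangle}=\Pr_z\Bigl[\sum_iu_iL_i(z)=0\Bigr]\le m/Q.
\]
Expand $Y$ in a basis of $\F$ over $\F_2$, and let $Y'\in\cM$ be a nonzero component. If $s^TY=0$ then $s^TY'=0$. Averaging the last display over $u$ in the column space of $Y'$ gives $\Pr[s^TY'=0]\le2^{-\kappa}+m/Q$.

When $s^TY\ne0$, the value $\Phi_{Y,z,z'}(a)$ is a nonzero multilinear polynomial in $z'$. Altogether,
\[
\E_{z,z'}2^{-\rank\Phi_{Y,z,z'}}=\Pr_{a,z,z'}[\Phi_{Y,z,z'}(a)=0]\le(2m+1)/Q,
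\]
and Markov's inequality finishes the proof.
\end{proof}

We also need to check membership in $\cM_\F$ locally. The following lemma does this, and is proved in Appendix~\ref{app}. Let $\nu=4m+1$ and $\Delta=8m+1$.

\begin{lemma}\label{lem:encode}
There are a linear map $Y\mapsto G_Y$ from $\cM_\F$ to polynomials of degree at most $\Delta$ on $\F^\nu$, points $\pt(z,z')\in\F^\nu$, and systems $E_p$ for $p\in\F^\nu$, with the following properties. Each $E_p$ consists of homogeneous $\F$-linear equations in the values of a function at $13m$ or fewer points, and can be computed in time $2^{O(\kappa m)}$.
\begin{enumerate}
\item $G_Y(\pt(z,z'))=Y(z,z')$, and $G_Y$ satisfies every $E_p$.
\item A polynomial of degree at most $\Delta$ that is not of the form $G_Y$ satisfies $E_p$ for at most a $13m/Q$ fraction of $p$.
\end{enumerate}
\end{lemma}

\section{A Game with Low-Rank Labels}

We now pass a surface through all the points needed in the previous section, and compare it with a table of points.

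A \emph{context} is a tuple $v=(z,z',p,o,e)$ with $z,z'\in\F^m$, $p,o,e\in\F^\nu$ and $e\ne0$. It has $2\kappa$ \emph{special points} $P_0,\dots,P_{2\kappa-1}$. The first ones are
\[
P_j=\pt(z^{2^j},z')\quad(0\le j<\kappa),\qquad P_\kappa=\pt(0,z'),\qquad P_{\kappa+1}=\pt(0,0).
\]
The others are the points of $E_p$, padded by repetition. Fix distinct elements $t_0,\dots,t_{2\kappa}\in\F$. Let $C_v\colon\F\to\F^\nu$ be the curve of degree at most $2\kappa$ with $C_v(t_j)=P_j$ for $j<2\kappa$ and $C_v(t_{2\kappa})=o$.

A \emph{position} is a triple $\pi=(v,t,y)$ with $t\in\F\setminus\{t_0,\dots,t_{2\kappa-1}\}$ and $y\in\F$. Its \emph{point} is
\[
q(\pi)=C_v(t)+ye.
\]
For a uniform position, $C_v(t)$ is uniform and independent of $e$, because $o$ is. So $C_v(t)+\F e$ is a uniform line, and $q(\pi)$ is a uniform point on it.

A \emph{surface polynomial} is a polynomial $g(t,y)$ of degree at most $2\kappa\Delta$ in $t$ and at most $\Delta$ in $y$. An example is the restriction $G|_v(t,y)=G(C_v(t)+ye)$ of a polynomial $G$ of degree at most $\Delta$. A nonzero surface polynomial vanishes at the pair $(t,y)$ of a random position with probability at most
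\[
\sigma:=\frac{2\kappa\Delta}{Q-2\kappa}+\frac\Delta Q=O(\kappa^2/Q).
\]
We write $g[j]=g(t_j,0)$ and regard it as the value that $g$ claims for $P_j$. This gives a meaning to the statement that $g$ satisfies $E_p$. We also set
\[
\Phi_g(a)=\sum_{j<\kappa}a^{2^j}g[j].
\]

\begin{definition}
A surface polynomial $g$ is \emph{admissible} for $v$ if $g\ne0$, $g$ satisfies $E_p$, and $\rank\Phi_g<\kappa/2$.
\end{definition}

\begin{theorem}\label{thm:game}
Suppose that $\varphi$ is unsatisfiable. Let $\eta\colon\F^\nu\to\F$ be arbitrary, and for each $v$ in some set of contexts let $g_v$ be admissible for $v$. Then
\[
\Pr_{\pi=(v,t,y)}\bigl[g_v\text{ is defined and }g_v(t,y)=\eta(q(\pi))\bigr]=O(\theta).
\]
\end{theorem}

\begin{proof}
Let $\mathcal G$ be the list that Lemma~\ref{lem:list} gives for $\eta$. The polynomials $y\mapsto g_v(t,y)$ form a randomized lines oracle, with zero in place of any undefined $g_v$. So the probability in question is at most
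\[
3\theta+\sum_{G\in\mathcal G}\Pr\bigl[g_v\text{ is defined and }g_v(t,y)=G|_v(t,y)\bigr].
\]
Fix $G\in\mathcal G$. Contexts with $g_v\ne G|_v$ contribute at most $\sigma$. In the remaining contexts $G|_v$ is admissible, and we bound the probability of this.

If $G$ is not of the form $G_Y$, the probability is at most $13m/Q$ by Lemma~\ref{lem:encode}. If $G=G_0=0$, it is zero. If $G=G_Y$ with $Y\ne0$, then $\Phi_{G|_v}=\Phi_{Y,z,z'}$, and Lemma~\ref{lem:local} bounds it by $(2m+1)Q^{-1/2}$.

The total is at most $3\theta+(2/\theta)\cdot O(\kappa^2Q^{-1/2})$. This is $O(\theta)$ because $\theta\ge Q^{-1/5}$.
\end{proof}

\section{A Not-All-Equal Test for Short Codes}

In this section we attach a short code to each context and analyze the test \eqref{eq:quad} on these codes.

\subsection{The code and its characters}

A \emph{label} for the context $v$ is a pair $(g,\xi)$, where $\xi\in\F$ and $g$ is a surface polynomial that satisfies $E_p$ and
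\begin{equation}\label{eq:label}
g[\kappa+1]=1,\qquad g[j]=\xi^{2^j}g[\kappa]\quad(0\le j<\kappa).
\end{equation}
In particular, every label satisfies
\begin{equation}\label{eq:product}
\Phi_g(a)=\Tr(a\xi)\,g[\kappa]\qquad\text{for all }a\in\F.
\end{equation}
We define three spaces of Boolean functions on the set of labels of $v$:
\begin{itemize}
\item $W_v$ consists of the functions that are $\F_2$-linear in $g$. It contains the constants, since $g[\kappa+1]=1$.
\item $\Gamma_v$ consists of the functions $c+\Tr(a\xi)$, for $c\in\F_2$ and $a\in\F$.
\item $V_v$ is the span of the products $w\gamma$ with $w\in W_v$ and $\gamma\in\Gamma_v$.
\end{itemize}
The $V_v$-short code of a label lists the values of all $f\in V_v$ at that label. We have
\begin{equation}\label{eq:dim}
\dim V_v\le(\kappa+1)\cdot\kappa(2\kappa\Delta+1)(\Delta+1)=O(\kappa^3m^2).
\end{equation}

Every $\alpha\in V_v^*$ extends to a functional on all Boolean functions of labels. So there is a set $S$ of labels with $\alpha(f)=\sum_{(g,\xi)\in S}f(g,\xi)$. For $\gamma\in\Gamma_v$, define the \emph{column} of $\alpha$ at $\gamma$ to be the surface polynomial
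\[
g_{\alpha,\gamma}=\sum_{(g,\xi)\in S}\gamma(\xi)\,g.
\]
Each bit of each of its coefficients is a value $\alpha(w\gamma)$ with $w\in W_v$, so it does not depend on the choice of $S$. The map $\gamma\mapsto g_{\alpha,\gamma}$ is $\F_2$-linear, and we call its rank the \emph{rank of $\alpha$}.

\begin{lemma}\label{lem:column}
Every column $g_{\alpha,\gamma}$ satisfies $E_p$, has $g_{\alpha,\gamma}[\kappa+1]=\alpha(\gamma)$, and has
\[
\rank\Phi_{g_{\alpha,\gamma}}\le\rank\alpha.
\]
\end{lemma}

\begin{proof}
The first claim holds because $E_p$ is linear and homogeneous, and the second follows from \eqref{eq:label}.

For the third, write $\gamma=c+\Tr(b\xi)$ and $\gamma_a=\Tr(a\xi)$. Consider the linear map $\Lambda(g)=c\,g[\kappa]+\Phi_g(b)$ on surface polynomials. By \eqref{eq:product}, every label satisfies $\Lambda(g)=\gamma(\xi)\,g[\kappa]$. Using \eqref{eq:product} once more,
\[
\Phi_{g_{\alpha,\gamma}}(a)=\sum_{(g,\xi)\in S}\gamma(\xi)\,\gamma_a(\xi)\,g[\kappa]
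=\sum_{(g,\xi)\in S}\gamma_a(\xi)\,\Lambda(g)=\Lambda(g_{\alpha,\gamma_a}).
\]
Thus $\Phi_{g_{\alpha,\gamma}}$ factors through the map $a\mapsto g_{\alpha,\gamma_a}$, whose rank is at most $\rank\alpha$.
\end{proof}

\subsection{The test}

Let $\Omega=\F_2\times\F$. For a position $\pi=(v,t,y)$ and $\omega=(c,a)\in\Omega$, define $w_{\pi,\omega}\in W_v$ by
\[
w_{\pi,\omega}(g,\xi)=c+\Tr(a\,g(t,y)).
\]
The test reads a table indexed by the pairs $(v,f)$ with $f\in V_v$.

\begin{center}
\fbox{\begin{minipage}{0.92\linewidth}
\textsf{NAE test}
\begin{itemize}
\item Choose $q\in\F^\nu$ and $\omega\in\Omega$ uniformly.
\item Choose two independent uniform positions $\pi,\pi'$ with point $q$. Let $v,v'$ be their contexts.
\item Choose $f\in V_v$, $f'\in V_{v'}$ and $\gamma\in\Gamma_{v'}$ uniformly.
\item Accept unless the table has the same value at all of
\[
(v,f),\quad(v,f+w_{\pi,\omega}),\quad(v',f'),\quad(v',f'+1+w_{\pi',\omega}\gamma).
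\]
\end{itemize}
\end{minipage}}
\end{center}

The \emph{measure} of a set of pairs is the probability that it contains $(v,f)$, for a uniform context $v$ and a uniform $f\in V_v$.

\begin{theorem}\label{thm:test}
The test has the following properties.
\begin{itemize}
\item \textup{(Completeness)} If $\varphi$ is satisfiable, some Boolean table is accepted with probability $1$.
\item \textup{(Soundness)} If $\varphi$ is unsatisfiable and $A$ has measure $\delta$, then all four queries lie in $A$ with probability at least $\delta^6-O(\theta)$.
\end{itemize}
\end{theorem}

\paragraph{Completeness.}
Let $x$ satisfy $\varphi$. Put $Y_{ij}=X_i(x)X_j(x)$, so that $Y\in\cM$, and put $X(z)=\sum_iX_i(x)L_i(z)$. Then
\[
Y(z,z')=X(z)X(z'),\qquad X(z^{2^j})=X(z)^{2^j},\qquad X(0)=1.
\]
So $(G_Y|_v,X(z))$ is a label for each context $v$. Let the table at $(v,f)$ be the value of $f$ at this label.

The functions $w_{\pi,\omega}$ and $w_{\pi',\omega}$ both take the value $c+\Tr(aG_Y(q))$ at their labels. If this value is $1$, the first two answers differ. If it is $0$, the last two differ.

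\paragraph{Soundness.}
Let $A_v\colon V_v\to\{0,1\}$ be the indicator of $A$ in the context $v$, and let $\delta_v$ be its mean. For a position $\pi$ with context $v$, define
\[
B_\pi(\omega)=\E_fA_v(f)A_v(f+w_{\pi,\omega}),\qquad
R_\pi(\omega)=\E_{f,\gamma}A_v(f)A_v(f+1+w_{\pi,\omega}\gamma).
\]
The probability that we must bound from below is $\E_{q,\pi,\pi'}\E_\omega B_\pi(\omega)R_{\pi'}(\omega)$.

Give $\Omega$ the nondegenerate pairing $\langle(c,a),(c',a')\rangle=cc'+\Tr(aa')$. For $\pi=(v,t,y)$, $\alpha\in V_v^*$ and $\gamma\in\Gamma_v$, put
\[
\beta_\pi(\alpha,\gamma)=\bigl(\alpha(\gamma),\,g_{\alpha,\gamma}(t,y)\bigr)\in\Omega.
\]
Then $\alpha(w_{\pi,\omega}\gamma)=\langle\omega,\beta_\pi(\alpha,\gamma)\rangle$. So \eqref{eq:cayley} gives
\begin{align}
B_\pi(\omega)&=\sum_\alpha\hat A_v(\alpha)^2\,(-1)^{\langle\omega,\beta_\pi(\alpha,1)\rangle},\label{eq:B}\\
R_\pi(\omega)&=\sum_\alpha\hat A_v(\alpha)^2\,(-1)^{\alpha(1)}\,\E_\gamma(-1)^{\langle\omega,\beta_\pi(\alpha,\gamma)\rangle}.\nonumber
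\end{align}
Multiply these and average over $\omega$. Only the terms in which the two values of $\beta$ coincide survive. Separating those in which the common value is zero, we get
\begin{multline}\label{eq:split}
\E_\omega B_\pi R_{\pi'}=\bigl(\E_\omega B_\pi\bigr)\bigl(\E_\omega R_{\pi'}\bigr)\\
+\sum_{\alpha,\alpha'}\hat A_v(\alpha)^2\hat A_{v'}(\alpha')^2(-1)^{\alpha'(1)}
\Pr_\gamma\bigl[\beta_\pi(\alpha,1)=\beta_{\pi'}(\alpha',\gamma)\ne0\bigr].
\end{multline}
The next two lemmas treat the two parts.

\begin{lemma}\label{lem:pos}
For every position $\pi$ with context $v$, we have $\E_\omega B_\pi\ge\delta_v^2$ and $\E_\omega R_\pi\ge\delta_v^4$.
\end{lemma}

\begin{proof}
By \eqref{eq:B}, $\E_\omega B_\pi$ is a sum of squares that includes $\hat A_v(0)^2=\delta_v^2$.

For the second bound, fix $\omega$ and write $w=w_{\pi,\omega}$. Let a bar denote averaging over cosets of the subspace $w\Gamma_v$. Then
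\[
R_\pi(\omega)=\E_f\bar A_v(f)\bar A_v(f+1).
\]
Let $J(f)=A_v(f)A_v(f+1+w)$. We have $\bar J(f)\le\bar A_v(f)$. We also have $\bar J(f)\le\bar A_v(f+1+w)=\bar A_v(f+1)$, because $w\in w\Gamma_v$. Therefore
\[
R_\pi(\omega)\ge\E_f\bar J(f)^2\ge\bigl(\E_fJ(f)\bigr)^2=B_\pi\bigl(\omega+(1,0)\bigr)^2.
\]
Averaging over $\omega$ gives $\E_\omega R_\pi\ge(\E_\omega B_\pi)^2\ge\delta_v^4$.
\end{proof}

\begin{lemma}\label{lem:error}
If $\varphi$ is unsatisfiable, the sum in \eqref{eq:split} has expected absolute value $O(\theta)$.
\end{lemma}

\begin{proof}
We define a random function $\eta\colon\F^\nu\to\F$. For each $q$, choose a uniform position $\pi$ with point $q$, and choose $\alpha$ with probability $\hat A_v(\alpha)^2$. Let $\eta(q)$ be the second coordinate of $\beta_\pi(\alpha,1)$. With the leftover probability, set $\eta(q)=0$.

If $\beta_{\pi'}(\alpha',\gamma)\ne0$ then $g_{\alpha',\gamma}\ne0$, since $\alpha'(\gamma)=g_{\alpha',\gamma}[\kappa+1]$. Hence, for some fixed outcome $\eta$, the expected absolute value is at most
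\begin{equation}\label{eq:win}
\E_{\pi'=(v',t,y)}\sum_{\alpha'}\hat A_{v'}(\alpha')^2\,
\Pr_\gamma\bigl[g_{\alpha',\gamma}\ne0\text{ and }g_{\alpha',\gamma}(t,y)=\eta(q(\pi'))\bigr].
\end{equation}

First fix $v'$ and an $\alpha'$ of rank at least $\kappa/2$. For each $(t,y)$, the map $\gamma\mapsto g_{\alpha',\gamma}(t,y)$ is $\F_2$-linear, so no value is more likely than zero. Moreover,
\[
\Pr_{\gamma,t,y}[g_{\alpha',\gamma}(t,y)=0]\le\Pr_\gamma[g_{\alpha',\gamma}=0]+\sigma\le Q^{-1/2}+\sigma.
\]
So these characters contribute at most $Q^{-1/2}+\sigma$ to \eqref{eq:win}.

If $\alpha'$ has rank less than $\kappa/2$, then by Lemma~\ref{lem:column} each of its nonzero columns is admissible. The pair $(\alpha',\gamma)$ is chosen independently of $(t,y)$. Fixing the best such column for each $v'$, Theorem~\ref{thm:game} bounds the contribution of these characters by $O(\theta)$.
\end{proof}

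To finish, let $\delta(q)$ be the average of $\delta_v$ over the positions with point $q$, so that $\E_q\delta(q)=\delta$. The positions $\pi$ and $\pi'$ are independent given $q$. By Lemma~\ref{lem:pos} and convexity, the first part of \eqref{eq:split} has expectation at least
\[
\E_q\delta(q)^2\,\delta(q)^4\ge\delta^6.
\]
Together with Lemma~\ref{lem:error}, this proves Theorem~\ref{thm:test}.

\section{Hardness of Hypergraph Coloring}

It remains to turn the test into an unweighted uniform hypergraph and to choose $\kappa$.

\begin{theorem}\label{thm:main}
Fix $k\ge4$. Given a 3CNF formula $\varphi$ on $n$ variables and an integer $\kappa\ge\log^2n$, one can construct in deterministic time $2^{O(\kappa^3\log^2\kappa\,\log^2n)}$ a $k$-uniform hypergraph such that:
\begin{itemize}
\item if $\varphi$ is satisfiable, the hypergraph is 2-colorable;
\item if $\varphi$ is unsatisfiable, every independent set has density at most $2^{-\Omega(\kappa)}$.
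\end{itemize}
\end{theorem}

\begin{proof}
Let $M=O(\kappa^3m^2)$ be the bound in \eqref{eq:dim}. The vertex set consists of $Q\cdot2^M/|V_v|$ copies of each pair $(v,f)$. Every context thus has the same number of vertices, and every pair has at least $Q$ copies. A set of $k$ vertices is an edge if the set of pairs underlying it is exactly the set of pairs queried in some outcome of the test.

There are $2^{O(\kappa m)}$ contexts, and each has $2^{O(\kappa^2m^2)}$ labels. So the spaces $V_v$ and the edges can be listed by brute force in time $2^{O(\kappa^3m^2)}$.

\emph{Completeness.} Color each copy of $(v,f)$ by the table of Theorem~\ref{thm:test}. Every edge then receives both colors.

\emph{Soundness.} Let $I$ be an independent set of density $\rho$. Let $A$ be the set of pairs that have at least $k$ copies in $I$. Its measure $\delta$ is at least $\rho-k/Q$. Suppose that some outcome of the test had all its queries in $A$. Since $k\ge4$, we could choose $k$ distinct vertices of $I$ whose underlying pairs are exactly these queries, and they would form an edge. So no such outcome exists, and Theorem~\ref{thm:test} gives $\delta^6=O(\theta)$. Hence $\rho\le k/Q+O(\theta^{1/6})=2^{-\Omega(\kappa)}$.
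\end{proof}

\begin{proof}[Proof of Theorems~\ref{ithm:four} and~\ref{ithm:all}]
We may assume $\e<1/3$. Take $\kappa=\lceil(\log n)^{K}\rceil$ with $K=\lceil2/\e\rceil$. The reduction of Theorem~\ref{thm:main} runs in time $2^{\polylog n}$, and for large $n$ the number of vertices satisfies $\log N\le\kappa^{3+3/K}$. Hence $(\log N)^{1/3-\e}=o(\kappa)$. So when $\varphi$ is unsatisfiable, every independent set has size less than $N/2^{(\log N)^{1/3-\e}}$. This is Theorem~\ref{ithm:all}.

A proper coloring with $2^{(\log N)^{1/3-\e}}$ colors has a color class of at least that size, so it certifies that $\varphi$ is satisfiable. Theorem~\ref{ithm:four} follows by taking $k=4$.
\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Let $\mathcal G$ consist of all polynomials of degree at most $\Delta$ that agree with $\eta$ on at least a $\theta$ fraction of the points. Two distinct such polynomials agree with each other on at most a $\Delta/Q$ fraction. If $\mathcal G$ had $L=\lceil2/\theta\rceil$ members, inclusion--exclusion would give
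\[
1\ge L\theta-\binom L2\frac\Delta Q\ge2-o(1),
\]
which is false. So $|\mathcal G|\le2/\theta$.

Let $U$ be the set of points at which $\eta$ agrees with no member of $\mathcal G$. Suppose that some lines oracle has $\Pr[q\in U\text{ and }h_\ell(q)=\eta(q)]\ge3\theta$. Form $\eta'$ by replacing the values of $\eta$ outside $U$ with independent uniform values.

Since $\theta\ge6/Q$, the Chernoff bound shows that a fixed polynomial agrees with $\eta'$ at $\theta Q^\nu$ or more points outside $U$ with probability at most $2^{-\theta Q^\nu}$. There are at most $2^{\kappa(\Delta+1)^\nu}$ polynomials of degree at most $\Delta$, and $\kappa(\Delta+1)^\nu<\theta Q^\nu$. So we can fix $\eta'$ such that this happens for none of them.

The oracle still agrees with $\eta'$ with probability at least $3\theta$. By Theorem~\ref{thm:ldt}, some $G$ agrees with $\eta'$ at $2\theta Q^\nu$ or more points. More than $\theta Q^\nu$ of these lie in $U$, where $\eta'=\eta$. Hence $G\in\mathcal G$, which contradicts the definition of $U$.
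\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:encode}]
Put $\mu=2m$, and view a matrix $Y$ as a vector indexed by $\{0,1\}^\mu$. By Gaussian elimination, compute a $2^\mu\times2^\mu$ binary matrix $H$ whose kernel over $\F_2$ is $\cM$. Its kernel over $\F$ is then $\cM_\F$. Let $\tilde H(u,s)$ be the multilinear extension of $H$ to $\F^\mu\times\F^\mu$.

Write a point of $\F^\nu$ as $p=(u,s,r)\in\F^\mu\times\F^\mu\times\F$. Fix distinct $r_{-1},r_0,\dots,r_\mu\in\F$, with Lagrange polynomials $l_{-1},\dots,l_\mu$. For a function $G$ on $\F^\nu$, put $Z(u,s)=G(u,s,r_{-1})$ and $S_j(u,s)=G(u,s,r_j)$ for $0\le j\le\mu$. Let $s^{j\to b}$ denote $s$ with its $j$th coordinate set to $b$. The system $E_p$ is
\begin{align*}
Z(u,s)&=(1+s_j)\,Z(0,s^{j\to0})+s_j\,Z(0,s^{j\to1})&&(1\le j\le\mu),\\
S_\mu(u,s)&=\tilde H(u,s)\,Z(u,s),\\
S_{j-1}(u,s)&=S_j(u,s^{j\to0})+S_j(u,s^{j\to1})&&(1\le j\le\mu),\\
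G(u,s,r)&=\textstyle\sum_{j=-1}^{\mu}l_j(r)\,G(u,s,r_j),\\
S_0(u,s)&=0.
\end{align*}
It involves at most $5\mu+3\le13m$ points.

The first line holds for all $p$ exactly when $Z$ is independent of $u$ and multilinear in $s$. In other words, $Z(u,s)$ is the multilinear extension of some vector $Y$. The next three lines then determine $G$ as a linear function of $Y$, which we call $G_Y$. Its degree is at most $3\mu+(\mu+1)=\Delta$. With $\pt(z,z')=(0,(z,z'),r_{-1})$ we have $G_Y(\pt(z,z'))=Y(z,z')$.

For $G_Y$ we have
\[
S_0(u,s)=\sum_{i\in\{0,1\}^\mu}\tilde H(u,i)\,Y_i.
\]
This is the multilinear extension of $HY$, so the last line holds identically exactly when $Y\in\cM_\F$. Thus the functions that satisfy every $E_p$ are precisely the $G_Y$ with $Y\in\cM_\F$.

Any other polynomial of degree at most $\Delta$ violates one of the equations for some $p$. The difference between the two sides of that equation is a nonzero polynomial in $p$ of degree at most $\Delta+2\mu\le13m$. It therefore vanishes for at most a $13m/Q$ fraction of $p$.
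\end{proof}

\end{document}
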